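\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm,a4paper]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\uu}{\mathbf u}
\newcommand{\ff}{\mathbf f}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\p}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\fy}{\varphi}
\newcommand{\lec}{\lesssim}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Blow-up and scattering for the 3D Zakharov system]{Blow-up and scattering to the ground states for the 3D radial Zakharov system}
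\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35Q55, 35B44, 37K40}

\begin{abstract}
Guo and Nakanishi showed that a radial solution of the 3D Zakharov system with energy at most slightly above the ground state either scatters, is trapped by the ground state, or grows up. They left open whether growup is finite time blow-up, and whether trapped solutions scatter to a ground state. We answer the first question for every ion sound speed and with no restriction on the energy: all forward global radial solutions are bounded in the energy space. We answer the second for all but finitely many sound speeds, with no spectral hypothesis and no numerical input. For those speeds, the classification is as precise as that of Nakanishi and Schlag for the cubic Schr\"odinger equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the long time behavior of the Zakharov system
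\[
 i\dot u-\Delta u=nu,\qquad \ddot n/\al^2-\Delta n=-\Delta|u|^2
\]
for $(u,n):\R^{1+3}\to\C\times\R$. It is a model of Langmuir turbulence \cite{Zak}, in which $\al>0$ is the ion sound speed. With $D:=\sqrt{-\Delta}$ and $N:=n-iD^{-1}\dot n/\al$, it becomes
\begin{equation}\label{Z}
 (i\p_t-\Delta)u=nu,\qquad (i\p_t+\al D)N=\al D|u|^2,\qquad n=\re N.
\end{equation}
We work with $\uu=(u,N)$ in the radial energy space $\HH:=H^1_{\rm rad}(\R^3)\times L^2_{\rm rad}(\R^3)$. The energy and the mass
\[
 E(\uu):=\int\tfrac12|\nabla u|^2+\tfrac14|N|^2-\tfrac12n|u|^2\,dx,\qquad M(\uu):=\tfrac12\|u\|_2^2
\]
are conserved, and the free propagator is $U(t):=(e^{-it\Delta},e^{i\al tD})$.

The system is locally well-posed in $\HH$, with existence time depending on the norm of the data and with persistence of regularity \cite{BC,GTV}. In particular, on a compact time interval every solution is a limit in $C_t\HH$ of radial $H^\infty$ solutions, which we call smooth. We write $T^*$ for the forward maximal existence time.

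Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$, and put
\[
 Q_\la:=\la Q(\la x),\qquad \QQ_{\la,\theta}:=(e^{-i\theta}Q_\la,Q_\la^2),\qquad d(\uu):=\inf_{\theta\in\R}\|\uu-\QQ_{1,\theta}\|_\HH .
\]
Then $\QQ_{\la,\theta+\la^2t}$ solves \eqref{Z}. Small solutions in $\HH$ scatter \cite{GN}. Merle \cite{Merle} proved that radial solutions of negative energy \emph{grow up}, that is, become unbounded in finite or infinite time. Guo, Nakanishi and Wang \cite{GNW} obtained the dichotomy between scattering and growup below the ground state. Recently, Guo and Nakanishi treated the larger region\footnote{We write $\e^2$, as in the proofs of \cite{GN26}.}
\[
 \HH^\e:=\{\uu\in\HH\mid (E+M)(\uu)<(E+M)(\QQ_{1,0})+\e^2\}.
\]

\begin{thmA}[{\cite[Theorems 1.1 and 1.2]{GN26}}]
For each $\al>0$ there is $C>0$ such that, for all small $\e>0$, every solution in $\HH^\e$ satisfies exactly one of the following:
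\begin{itemize}
\item[(a)] $T^*=\infty$ and $U(-t)\uu(t)$ converges in $\HH$ as $t\to\infty$;
\item[(b)] $T^*=\infty$ and $d(\uu(t))\le C\e$ for large $t$;
\item[(c)] $\limsup_{t\to T^*}\|\uu(t)\|_\HH=\infty$.
\end{itemize}
The same holds for negative time, and all nine combinations occur. The data in \textup{(b)} form a Lipschitz manifold of codimension one.
\end{thmA}

For the cubic Schr\"odinger equation (NLS), Nakanishi and Schlag \cite{NS} have scattering to a ground state in place of (b), building on \cite{Sch,Bec}, and finite time blow-up in place of (c). Both improvements are left open for \eqref{Z} in \cite[Remark 1]{GN26}.

Since then, Yin \cite{Yin} has constructed particular blow-up solutions in 3D, and Liu \cite{Liu} has proved finite time blow-up for all radial solutions of negative energy. Liu's theorem does not reach the ground states, whose energy is positive. We know of no earlier asymptotic stability result for solitary waves of the Zakharov system. In one dimension, Martel and Rialland \cite{MR} excluded internal modes for small solitary waves.

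Our main result is the following.

\begin{thm}\label{thm:main}
There is a finite set $\EE\subset(0,\infty)$ with the following property. Let $\al\notin\EE$, and let $\e>0$ be small, depending on $\al$. Then every solution of \eqref{Z} in $\HH^\e$ satisfies exactly one of \textup{(1)--(3)}.
\begin{enumerate}
\item It scatters to $0$: $T^*=\infty$ and $U(-t)\uu(t)$ converges in $\HH$.
\item It scatters to a ground state: $T^*=\infty$, and there are $\la_+>0$, $\uu_+\in\HH$ and a $C^1$ function $\theta$ with $\dot\theta(t)\to\la_+^2$ such that
\begin{equation}\label{scatQ}
 \lim_{t\to\infty}\|\uu(t)-\QQ_{\la_+,\theta(t)}-U(t)\uu_+\|_\HH=0.
\end{equation}
\item It blows up in finite time: $T^*<\infty$.
\end{enumerate}
These cases coincide with \textup{(a)--(c)}, so the remaining assertions of Theorem A apply to them. For $\al\in\EE$ the same holds with \textup{(b)} in place of \textup{(2)}.
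\end{thm}

It follows from Theorem A and the next two theorems, whose proofs do not use \cite{GN26}. The first has no restriction on the energy or on $\al$.

\begin{thm}\label{thm:bdd}
Let $\al>0$ and let $\uu$ be any solution of \eqref{Z} in $\HH$.
\begin{enumerate}
\item If $T^*=\infty$, then $\limsup_{t\to\infty}\|\uu(t)\|_\HH\le C(\al,E,M)<\infty$.
\item If $T^*<\infty$, then $\int_0^{T^*}\|\nabla u(t)\|_2^2\,dt=\infty$.
\end{enumerate}
Moreover, $T^*:\HH\to(0,\infty]$ is continuous. In particular, the set of data that blow up in finite time is open.
\end{thm}

Thus growup also means finite time blow-up in the dichotomy of \cite{GNW} and in the threshold classification \cite[Theorem 1.3]{GN26}.

\begin{thm}\label{thm:stab}
For each $\al\notin\EE$ there is $\de_0>0$ such that every solution in $C([0,\infty);\HH)$ with $\de:=\sup_{t\ge0}d(\uu(t))\le\de_0$ scatters to a ground state, with $|\la_+-1|+\|\uu_+\|_\HH\lec\de$.
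\end{thm}

\begin{rem}
Since $\EE$ is finite, all large and all small $\al$ are covered. The scaling $(u,N)\mapsto(\la u,\la^2N)(\la^2t,\la x)$ changes the speed $\al$ to $\la\al$. Hence, for \emph{every} fixed $\al$, the full trichotomy and Theorem \ref{thm:stab} hold around $\QQ_{\la,0}$ for all but finitely many $\la$, namely whenever $\al/\la\notin\EE$.
\end{rem}

\begin{rem}
The statement one would like is $\EE=\emptyset$, and we do not prove it. The set $\EE$ is defined in \eqref{defE} by an overdetermined ODE problem. It consists of the speeds at which the linearized system has a time periodic solution that does not radiate. Our proof of its finiteness gives no explicit bound on its size or location.
\end{rem}

There are three difficulties that are absent for NLS.

\begin{itemize}
\item \emph{The wave part of the virial} (Section \ref{s:vir}). At a fixed radius, the virial obeys only a linear differential inequality. Liu \cite{Liu} overcame this for $E<0$ by letting the radius shrink to zero, and we use his multiplier and his argument. For general $E$ they give a bound on the time averages of $\|\nabla u\|_2^2$. A continuation criterion then turns this into a pointwise bound.

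\item \emph{The spectrum} (Sections \ref{s:spec}--\ref{s:led}). The sound waves fill the spectral gap of NLS, so every real frequency is embedded in the continuous spectrum. The spectral results for NLS, such as \cite{CHS,Kim}, concern only $\al=\infty$. We treat the time frequency and the acoustic wave number as independent parameters. The non-radiating modes form a bounded analytic set, and a monotonicity identity shows that this set contains no curve. The time dependent phase is handled by an idea of Beceanu \cite{Bec}.

\item \emph{Quadratic terms with derivative loss} (Sections \ref{s:line} and \ref{s:scat}). We do not use the normal form of \cite{GN,GNW}. We close the estimates in $H^{1/2}\times L^2$ by local smoothing, a tool introduced into the local theory of \eqref{Z} by Kenig, Ponce and Vega \cite{KPV95}. Convergence in $H^1$ is then recovered by duality.
\end{itemize}

\subsection{Notation}
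Implicit constants may depend on $\al$, but never on a time interval. We write $\|\cdot\|_p$ for the spatial $L^p$ norm. For $\mu\in2^{\mathbb Z}$, the smooth Littlewood--Paley projections are $P_\mu$, $P_{\le\mu}$ and $P_{>\mu}$. We use the standard facts that $Q$ and its derivatives are $O(e^{-|x|})$, that $\p_rQ/Q\to-1$ at infinity, and that $-\Delta+1-3Q^2$ has no radial kernel; see \cite{CGNT}.

\section{Localized virial estimate and exclusion of growup}\label{s:vir}

In this section we prove Theorem \ref{thm:bdd}.

\subsection{A continuation criterion}

\begin{lem}\label{lem:cont}
There is $\eta_0=\eta_0(\al)>0$ such that if $\int_{t_0}^{t_1}\|\nabla u\|_2^2\,dt\le\eta_0$, then
\[
 \|\nabla u(t)\|_2^2+\|N(t)\|_2^2\le 4E+CM\|N(t_0)\|_2^4\qquad(t_0\le t\le t_1).
\]
\end{lem}

\begin{proof}
By Sobolev and H\"older, $\||u|^2\|_{\dot H^{1/2}}\lec\|\nabla|u|^2\|_{3/2}\lec\|\nabla u\|_2^2$. The Duhamel formula therefore gives $\|N(t)-e^{i\al(t-t_0)D}N(t_0)\|_{\dot H^{-1/2}}\lec\eta_0$. For small $\eta_0$, the Gagliardo--Nirenberg and Young inequalities yield
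\[
 \int n|u|^2dx\le C\eta_0\|\nabla u\|_2^2+C\|N(t_0)\|_2M^{1/4}\|\nabla u\|_2^{3/2}
 \le\tfrac12\|\nabla u\|_2^2+CM\|N(t_0)\|_2^4 .
\]
The claim follows from the conservation of energy.
\end{proof}

\subsection{Virial with a shrinking radius}
The computation in this subsection is that of Liu \cite{Liu}, based on Merle's identity \cite{Merle}. We repeat it because we make no assumption on the sign of $E$. For the rest of the section, constants also depend on an upper bound for $|E|+M$.

Let $v:=-D^{-1}\nabla\im N$. Then $\dot n=-\al\nabla\cdot v$, $\dot v=-\al\nabla(n-|u|^2)$ and $\|N\|_2^2=\|n\|_2^2+\|v\|_2^2$. The momentum density $p:=\im(u\nabla\bar u)+nv/\al$ satisfies
\[
 \dot p_j=-\textstyle\sum_l\p_l\big[2\re(\p_ju\,\p_l\bar u)+v_jv_l\big]+\p_j\big[\tfrac12\Delta|u|^2+n|u|^2+\tfrac12|v|^2-\tfrac12n^2\big].
\]
For $0<R\le1$, put $\rho:=(1+|x|^2/R^2)^{-1/2}$, $\chi:=\rho|x|/R=\sqrt{1-\rho^2}$, and
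\[
 y_R:=-\int\rho\,x\cdot p\,dx,\qquad \mathcal D_R:=\|\nabla u\|_2^2+\|v\|_2^2+\|\chi n\|_2^2 .
\]
We have $\p_r(r\rho)=\rho^3$, and $\vartheta:=3-\nabla\cdot(\rho x)=3-2\rho-\rho^3$ lies between $2\chi^2$ and $3\chi^2$. By radial symmetry,
\[
 \p_ty_R=-6E+\int(3-2\rho^3)|\nabla u|^2+(\tfrac32+\rho-\tfrac12\rho^3)|v|^2+\vartheta(\tfrac12n^2-n|u|^2)-\tfrac12|u|^2\Delta\vartheta\,dx .
\]
This extends to all solutions in $\HH$ by approximation. Now $\frac12n^2-n|u|^2\ge\frac14n^2-|u|^4$ and $|\Delta\vartheta|\lec R^{-2}$. The radial Sobolev inequality gives $\int\chi^2|u|^4\lec R^{-2}\|u\|_2^3\|\nabla u\|_2$. Hence
\begin{equation}\label{vir1}
 \p_ty_R\ge\tfrac12\mathcal D_R-CR^{-4}.
\end{equation}
Since $|\rho x|/R=\chi$ and $|\p_R(\rho x)|=\chi^3\le\chi$, we also have
\begin{equation}\label{vir2}
 \max(|y_R|/R,|\p_Ry_R|)\le\int\chi|p|\,dx\le M+\tfrac12A\mathcal D_R,\qquad A:=1+1/\al .
\end{equation}
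Along $R=R_0-(t-t_0)/(5A)$, with $R_0\le1$, these estimates give $\frac d{dt}(R^4y_R)\ge-C$. If the solution exists beyond the time at which $R=0$, then $R^4y_R\to0$ at that time. Thus
\begin{equation}\label{vir3}
 T^*>t_0+5AR_0\implies y_{R_0}(t_0)\le CR_0^{-3}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:bdd}]
Let $T^*=\infty$. Then $y_1\le C$ by \eqref{vir3}. By \eqref{vir1} and \eqref{vir2} we have $\dot y_1\ge|y_1|/A-C$, so also $y_1\ge-C$ for large $t$. Integrating \eqref{vir1}, we obtain
\[
 \int_{t-1}^t\|\nabla u\|_2^2\,ds\le C\qquad\text{for large }t.
\]
At some $t_0\in[t-1,t]$ we therefore have $\|\nabla u(t_0)\|_2\le C$, and then $\|N(t_0)\|_2\le C$ by conservation of energy. Divide $[t_0,t]$ into at most $1+C/\eta_0$ intervals to which Lemma \ref{lem:cont} applies. This bounds $\|\uu(t)\|_\HH$ and proves (1).

If $T^*<\infty$ and the integral in (2) were finite, the same subdivision would bound $\uu$ on $[0,T^*)$, contrary to the local theory. This proves (2).

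The local theory shows that $T^*$ is lower semicontinuous. Let $T^*<\infty$ and fix $R_0\in(0,1]$. By (2) and \eqref{vir1}, $y_{R_0}(t)\to\infty$ as $t\to T^*$. So the conclusion of \eqref{vir3} fails at some $t_0<T^*$, both for $\uu$ and for all solutions with nearby data. Their existence times are at most $T^*+5AR_0$. Since $R_0$ is arbitrary, $T^*$ is upper semicontinuous.
\end{proof}

\section{Reduction to the line and a bilinear estimate}\label{s:line}

From now on $x\in\R$. We represent a radial function $\fy$ on $\R^3$ by the odd function $\tilde\fy(x):=x\fy(|x|)$. Up to a constant factor this preserves the $H^s$ norms, and it turns $\Delta$ into $\p_x^2$ and $D$ into $|\p_x|$. We regard $Q$ as an even function on $\R$, and put $q:=xQ$ and $q_\la:=xQ_\la=q(\la x)$.

A complex wave component $N$ is represented by the real function
\[
 W:=w+e,\qquad w:=\re\tilde N\ \text{(odd)},\qquad e:=\p_x^{-1}|\p_x|\im\tilde N\ \text{(even)}.
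\]
The map $\tilde N\mapsto W$ is an isometry onto $L^2(\R;\R)$. For real radial $\fy_1,\fy_2$, separating real and imaginary parts shows that
\begin{equation}\label{transp}
 (i\p_t+\al D)N=\al D\fy_1-i\fy_2\iff(\p_t+\al\p_x)W=\al\p_x\tilde\fy_1-\tilde\fy_2 .
\end{equation}

On a given time interval we use the norms
\[
 X:=L^\infty_xL^2_t,\qquad X':=L^1_xL^2_t,\qquad \|h\|_S:=\sup_\mu\mu^{1/2}\|P_\mu h\|_{L^4_tL^\infty_x}.
\]
Let $H^j_\pm$ be the space of odd $h$ with $\langle x\rangle^{\pm2}h\in H^j(\R)$, and let $L^2_\pm:=H^0_\pm$. For odd $h$ we have $h(x)/x=\int_0^1h_x(sx)\,ds$, and so
\begin{equation}\label{hardy}
 \|h/x\|_X+\|h\|_{L^2_tH^1_-}\lec\|h_x\|_X,\qquad \|h/x\|_2\lec\|h_x\|_2 .
\end{equation}
We also write $(f|g):=\int_0^\infty f\bar g\,dx$, and $A_R:=\{R\le|x|<2R\}$ for $R\in2^{\mathbb Z}$.

\begin{lem}\label{lem:lin}
Let $(i\p_t-\p_x^2)h=F$ and $(\p_t+\al\p_x)W=G$ on an interval containing $t_0$. Then
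\begin{align*}
 \|h\|_{L^\infty_t\dot H^{1/2}}+\|h_x\|_X+\|h\|_S&\lec\|h(t_0)\|_{\dot H^{1/2}}+\|F\|_{X'},\\
 \|W\|_{L^\infty_tL^2}+\|W\|_X&\lec\|W(t_0)\|_2+\|G\|_{X'} .
\end{align*}
\end{lem}

\begin{proof}
The bounds for the first two norms of $h$ are the homogeneous, dual and inhomogeneous smoothing estimates of \cite[Section 2]{KPV93}. For free solutions, the bound in $S$ is the $L^4_tL^\infty_x$ Strichartz estimate. For the Duhamel term, Minkowski's inequality reduces it to point sources $F=f(t)\de(x-y)$ with $f\in L^2_t$. For these, the dual smoothing and Strichartz estimates bound the non-retarded integral. Since $2<4$, the Christ--Kiselev lemma \cite{CK} bounds the retarded one.

The Duhamel term for $W$ is dominated by $\al^{-1}\int|G(t-(x-y)/\al,y)|\,dy$, to which we apply Minkowski's inequality.
\end{proof}

A real term $a(t)h$ may be added to the equation for $h$, since it is removed by a phase factor that changes none of the norms. The next estimate handles all the quadratic terms.

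\begin{lem}\label{lem:bil}
For any $Y$ and any odd $h$,
\[
 \|Yh/x\|_{X'}\lec\|Y\|_X^{1/2}\|Y\|_{X\cap L^\infty_tL^2}^{1/2}\big(\|h\|_{L^\infty_tL^2}+\|h\|_S\big).
\]
\end{lem}

\begin{proof}
Normalize the last factor to be $1$, and let $b$ be the product of the other two. Then $\|Y\|_X\le b$, and $\|Y\|_{L^4_tL^2(A_R)}\lec R^{1/4}b$ by interpolation. For any function $g$, H\"older's inequality gives
\[
 \int_{A_R}\|Yg\|_{L^2_t}\frac{dx}{|x|}\lec b\min\big(\|g\|_{L^\infty_{t,x}},\,R^{-1/4}\|g\|_{L^4_tL^\infty(A_R)}\big).
\]
For $R\le1$, oddness and Bernstein's inequality give
\[
 \|h\|_{L^4_tL^\infty(A_R)}\lec\sum_\mu\min(1,R\mu)\mu^{-1/2}\lec R^{1/2},
\]
so $A_R$ contributes $O(bR^{1/4})$. For $R>1$ we use $\|P_{\le\mu}h\|_{L^\infty_{t,x}}\lec\mu^{1/2}$ and $\|P_{>\mu}h\|_{L^4_tL^\infty_x}\lec\mu^{-1/2}$ with $\mu\sim R^{-1/4}$. Then $A_R$ contributes $O(bR^{-1/8})$. Both bounds are summable.
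\end{proof}

\section{Linearized operator and its non-radiating modes}\label{s:spec}

In this section we define $\EE$ and prove that it is finite. Let $L:=-\p_r^2+1-Q^2$ on $r>0$, with the Dirichlet condition. Since $Lq=0$ and $q>0$, we have $L\ge0$, and $L$ has a bounded positive inverse on $q^\perp$.

The following fact is known \cite{CHS}. We give a short proof by the factorization of $L$ used in \cite{CGNT,Kim}.

\begin{lem}\label{lem:gap}
If $0<\om\le1$, $L\fy=\om\fy$, $\fy(0)=0$ and $\fy$ is bounded, then $\fy=0$.
\end{lem}

\begin{proof}
We may take $\fy$ real. The function $\eta:=\fy'-q'\fy/q$ is bounded and vanishes at $0$. It solves
\[
 \eta''=(1-\om+J/q^2)\eta,\qquad J:=2q'^2-2q^2+q^4/r^2 .
\]
From $q''=q-q^3/r^2$ we get $J'=-2q^4/r^3$. As $J(\infty)=0$, we have $J>0$. So $\eta^2$ is convex, bounded and zero at $0$, which forces $\eta=0$. Then $\fy$ is a multiple of $q$, and $\om\ne0$ gives $\fy=0$.
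\end{proof}

For parameters $\sigma,\tau$, consider the following problem for $\ff=(f,g)$ on $r\ge0$:
\begin{gather}
 Lf=g+Qw,\qquad Lg=\sigma f,\qquad w(r):=-2\int_r^\infty\cos\big(\sqrt\tau(y-r)\big)(Qf)'(y)\,dy,\label{ode}\\
 f(0)=g(0)=w(0)=(f|q)=0.\label{bc}
\end{gather}
Here $w$ is the decaying solution of $w''+\tau w=2(Qf)''$. In Section \ref{s:led}, the time frequency $\om$ will correspond to $(\sigma,\tau)=(\om^2,\om^2/\al^2)$. For $\sigma=\om^2\neq0$, the system is diagonalized by
\begin{equation}\label{diag}
 f_\pm:=f\pm g/\om,\qquad (L\mp\om)f_\pm=Qw .
\end{equation}

We call $\ff$ \emph{admissible} if $\ff$ and $\ff'$ are bounded and, in the case $\sigma>1$, $\ff(r)\to0$ as $r\to\infty$. Let $\Sigma$ be the set of $(\sigma,\tau)\in\R\times[0,\infty)$ for which \eqref{ode}--\eqref{bc} has a nonzero admissible solution. We define
\begin{equation}\label{defE}
 \EE:=\{\sqrt{\sigma/\tau}\mid(\sigma,\tau)\in\Sigma,\ \sigma>0,\ \tau>0\}.
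\end{equation}

\begin{prop}\label{prop:fin}
The set $\Sigma$, and hence $\EE$, is finite.
\end{prop}

\begin{proof}
\textbf{Step 1.} Analytic description of $\Sigma$.

Let $\mathsf A:=\left(\begin{smallmatrix}1&-1\\-\sigma&1\end{smallmatrix}\right)$, whose eigenvalues are $1\pm\sqrt\sigma$. Then \eqref{ode} reads $-\ff''+\mathsf A\ff=Q^2\ff+(Qw,0)$. The admissible solutions of the free equation $\ff_0''=\mathsf A\ff_0$ are as follows.
\begin{itemize}
\item[(I)] If $\sigma=1-\kappa^2$ with $\kappa\ge0$, they are $\ff_0=e^{-r\mathsf K}c$ with $c\in\C^2$. Here $\mathsf K:=(\mathsf A+\kappa)/\sqrt{2+2\kappa}$ is a square root of $\mathsf A$.
\item[(II)] If $\sigma=(\nu^2-1)^2$ with $\nu>\sqrt2$, they are $\ff_0=c\,e^{-\nu r}(1,1-\nu^2)$ with $c\in\C$.
\end{itemize}
We use the formula (II) for all $\nu>1$. For $\nu\le\sqrt2$ it is a subfamily of (I).

Let $\gamma_0\ge0$ be the slowest exponential decay rate in the family, and let $\gamma_1:=\max_\pm\re\sqrt{1\pm\sqrt\sigma}$. Then $0\le\gamma_1-\gamma_0\le\sqrt2$. Consider the Volterra equation
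\begin{equation}\label{volt}
 \ff(r)=\ff_0(r)-\int_r^\infty\frac{\sinh((y-r)\sqrt{\mathsf A})}{\sqrt{\mathsf A}}\big[Q^2\ff+(Qw,0)\big](y)\,dy .
\end{equation}
Put $\gamma:=\gamma_0-\frac14$ and $m(r):=\sup_{y\ge r}e^{\gamma y}(|\ff|+|\ff'|)(y)$. Uniformly for $|\im\sqrt\tau|\le\frac14$, the bracket in \eqref{volt} is $O(e^{-(2+\gamma)y}m(y))$. The kernel and its derivative are $O(e^{(\gamma_1+1/4)(y-r)})$. Since $\sqrt2+\frac12<2-\frac1{20}$, the integral contributes at most $C\int_r^\infty e^{-y/20}m(y)\,dy$ to $m(r)$.

So the Neumann series converges. The same bounds hold for nearby complex parameters. Thus the solution is linear in $c$ and holomorphic in $(\kappa,\tau)$, respectively $(\nu,\tau)$, near each real point with $\tau\ge0$, including those with $\kappa=0$. It satisfies $\ff-\ff_0=O(e^{-(2+\gamma)r})$.

Every admissible solution of \eqref{ode} arises in this way. Indeed, the bracket gains a factor $e^{-2r}$ over any exponential bound for $|\ff|+|\ff'|$. Finitely many applications of the variation of constants formula therefore give $m(0)<\infty$. Then the integral in \eqref{volt} converges, and its sum with $\ff$ is an admissible free solution.

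The conditions \eqref{bc} are linear in $c$. Let $Z_{\rm I}$ and $Z_{\rm II}$ be the sets of complex parameters $(\kappa,\tau)$ and $(\nu,\tau)$ at which they have a solution $c\ne0$. These are analytic sets, defined by the vanishing of minors. Their real points with $\tau\ge0$ and $\kappa\ge0$, respectively $\nu>1$, give exactly the points of $\Sigma$.

\medskip
\textbf{Step 2.} $\Sigma$ is bounded.

Let $|\sigma|$ be large. Then $\gamma_0=\gamma_1\sim|\sqrt{1\pm\om}|\sim|\sigma|^{1/4}$. We use the variables \eqref{diag} and the norm $\sup_{r,\pm}e^{\gamma_0r}(|f_\pm|+|f_\pm'|/\gamma_0)$. For all $\tau\ge0$ we have $|w(r)|\le2\int_r^\infty|(Qf)'|$, which is $O(e^{-(1+\gamma_0)r})$ times this norm. So the integral operator in \eqref{volt} has norm $O(1/\gamma_0)$. The norm of $\ff_0$ is comparable to the size of its $\pm$ components at $r=0$. Hence $f_\pm(0)=0$ implies $\ff_0=0$, and $\sigma$ is bounded on $\Sigma$.

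Suppose now that $(\sigma_j,\tau_j)\in\Sigma$, $\sigma_j\to\sigma$ and $\tau_j\to\infty$. We may assume that the solutions belong to one family and that $c_j\to c$ with $|c_j|=1$. The bounds of Step 1 are uniform in $j$, and by the equation they extend to $\ff_j''$. Integration by parts gives $|w_j(r)|\le2\tau_j^{-1/2}\int_r^\infty|(Qf_j)''|$. So $\ff_j$ converges to a nonzero admissible solution of
\[
 Lf=g,\qquad Lg=\sigma f,\qquad f(0)=g(0)=(f|q)=0 .
\]
If $\sigma=0$, then $g$ is a multiple of $q$ and $(g|q)=(Lf|q)=0$. So $g=0$, and then $f=0$.

If $\sigma\ne0$, then $Lf_\pm=\pm\om f_\pm$, and again $f_\pm=0$. For $\pm\om\notin(0,\infty)$ this follows from $L\ge0$, and for $\pm\om\in(0,1]$ from Lemma \ref{lem:gap}. For $\pm\om>1$, nonzero solutions are asymptotic to nonzero trigonometric functions and so do not tend to zero. This contradiction bounds $\tau$.

\medskip
\textbf{Step 3.} A monotonicity identity.

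Let $\ff_1,\ff_2$ be exponentially decaying solutions of \eqref{ode}--\eqref{bc}, with $\sigma_j$ real and $\tau_j$ possibly complex. Put $\fy_j:=\int_r^\infty w_j$, so that $\fy_j''+\tau_j\fy_j=-2(Qf_j)'$. Integrating by parts and using \eqref{bc}, we get
\begin{align*}
 (w_1|w_2)&=\tau_1(\fy_1|\fy_2)+2(Qf_1|w_2),\\
 (Lf_1|f_2)&=\sigma_1(L^{-1}f_1|f_2)+(w_1|Qf_2).
\end{align*}
Subtract the complex conjugates of the same identities with the indices exchanged. The coupling terms can then be eliminated, which leaves
\begin{equation}\label{mono}
 2(\sigma_1-\sigma_2)(L^{-1}f_1|f_2)+(\tau_1-\bar\tau_2)(\fy_1|\fy_2)=0 .
\end{equation}
A nonzero solution has $f\ne0$ and $w\ne0$, since $w=0$ implies $(Qf)''=0$ and hence $f=g=0$. Taking $\ff_1=\ff_2$ in \eqref{mono}, we see that $\tau$ must be real.

\medskip
\textbf{Step 4.} There are no curves.

Near any of its points, an analytic subset of $\C^2$ is that point alone, or a finite union of holomorphically parametrized curves through it, or a full neighborhood \cite[Chapter 1]{Chi}. In particular, its isolated points do not accumulate.

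Write $t$ for $\kappa$ or $\nu$. Call a point $(t_0,\tau_0)$ \emph{bad} if it is a non-isolated point of the complex set $Z_{\rm I}$ or $Z_{\rm II}$, it is real with $\tau_0\ge0$, and $\kappa>0$ or $\nu>1$, respectively. We claim that every bad point is a limit of bad points with strictly smaller $\sigma$.

Take a curve in the analytic set through $(t_0,\tau_0)$. For real $t$ near $t_0$ the solutions decay exponentially, so by Step 3, $\tau$ is real at every nearby point of the curve where $t$ is real. It follows that $t$ is not constant on the curve. By the open mapping theorem, the curve contains real points $(t_j,\tau_j)\to(t_0,\tau_0)$ with $\sigma(t_j)<\sigma(t_0)$.

Normalize the corresponding solutions by $|c_j|=1$. Along a subsequence they converge, with uniform exponential decay, to a nonzero solution at $(t_0,\tau_0)$. Apply \eqref{mono} to $\ff_j$ and this limit. Both inner products tend to positive numbers, so $\tau_j>\tau_0\ge0$ for large $j$. This proves the claim.

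If $Z_{\rm I}$ had bad points, then by Step 2 one of them would have maximal $\kappa$, contrary to the claim. So it has none. Since (II) is contained in (I) near $1<\nu<\sqrt2$, the set $Z_{\rm II}$ has no bad points with $\nu<\sqrt2$. If it had any others, one of them would have minimal $\nu$, again contrary to the claim.

By Step 2, the points of $\Sigma$ come from compact subsets of $Z_{\rm I}\cap\{\kappa\ge0\}$ and $Z_{\rm II}\cap\{\nu\ge\sqrt2\}$. Apart from those with $\kappa=0$, they are isolated in the analytic sets, hence finite in number. Those with $\kappa=0$ are the common zeros of finitely many analytic functions of $\tau\in[0,\infty)$. They form a bounded set, so they are also finite in number.
\end{proof}

\section{Local energy decay}\label{s:led}

In this section we prove the linear estimate around the ground state. Let $\Pi$ be the orthogonal projection onto $\C q$, and let $\Pi^\perp:=1-\Pi$. The right side of the estimate contains the data at both ends of the time interval. Because of this, only real frequencies enter the proof, and the unstable eigenvalue needs no separate treatment.

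\begin{prop}\label{prop:led}
Let $\al\notin\EE$. There is $a_0>0$ such that the following holds for any $T>0$ and any continuous $a:[0,T]\to[-a_0,a_0]$. Let $(z,W)\in C([0,T];H^1\times L^2)$, with $z$ odd and $W$ real, solve
\begin{equation}\label{linsys}
 (i\p_t+a+L)z=\Pi^\perp Qw+F,\qquad(\p_t+\al\p_x)W=2\al\p_x(Q\re z)+G,
\end{equation}
where $w$ is the odd part of $W$. Then $\|z_x\|_X+\|z\|_S+\|W\|_X\lec B$, where
\[
 B:=\sum_{t=0,T}\big(\|z(t)\|_{H^1}+\|W(t)\|_2\big)+\|F\|_{X'}+\|G\|_{X'}+\|(z|q)\|_{L^2_t}.
\]
\end{prop}

\begin{proof}
\textbf{Step 1.} An equation on the whole time axis.

Extend all functions by zero outside $[0,T]$. Let $\mathcal S_a$ be the retarded inverse of $i\p_t+a+1-\p_x^2$. Let $\mathcal T\fy$ be the odd part of the retarded solution of $(\p_t+\al\p_x)W=\al\p_x\fy$. Put $\mathcal K:=H^1_-\times H^1_-\times L^2_-$, and define an operator on $L^2(\R;\mathcal K)$ by
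\[
 \mathcal A_a\begin{pmatrix}z_+\\z_-\\w\end{pmatrix}:=
 \begin{pmatrix}\mathcal S_a[(Q^2+i\Pi)z_++\Pi^\perp Qw]\\ \overline{\mathcal S_a}[(Q^2-i\Pi)z_-+\Pi^\perp Qw]\\ \mathcal TQ(z_++z_-)\end{pmatrix}.
\]
It is bounded by Lemma \ref{lem:lin}. The vector $(1-\mathcal A_a)(z,\bar z,w)$ consists of the free retarded responses to $F-i\Pi z$, to $G$, and to the jumps at $t=0,T$. By the same lemma its norm is $O(B)$.

It suffices to bound $(1-\mathcal A_a)^{-1}$. Indeed, the terms containing $Q$ in \eqref{linsys} are then $O(B)$ in $X'$, and Lemma \ref{lem:lin} finishes the proof.

\medskip
\textbf{Step 2.} The Fourier multiplier for $a=0$.

Take the Fourier transform $\int e^{-i\om t}\,\cdot\,dt$, and put $k:=\om/\al$. Let $m:=\sqrt{1-\om}$ for $\om\le1$, and $m:=i\sqrt{\om-1}$ for $\om>1$. Passing to the limit from $\im\om<0$, we find that the multipliers of $\mathcal S_0$ and $\mathcal T$ are
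\begin{align*}
 \mathsf R(\om)\fy(r)&=\frac12\int_0^\infty\Big(\int_{|r-y|}^{r+y}e^{-ms}ds\Big)\fy(y)\,dy\qquad(r>0),\\
 \mathsf T(\om)\fy(x)&=\text{the odd part of }\int_{-\infty}^xe^{-ik(x-y)}\fy'(y)\,dy .
\end{align*}
By these formulas, $\mathsf R:L^2_+\to H^1_-$ and $\mathsf TQ:H^1_-\to L^2_-$ are compact and uniformly bounded, and they are Lipschitz in $m$ and $k$, respectively. So the multiplier $\mathsf M(\om)$ of $\mathcal A_0$ is a bounded, uniformly continuous family of compact operators on $\mathcal K$.

For large $|\om|$, the formulas also give
\[
 \|\mathsf R\|_{L^2_+\to L^2_-}\lec|\om|^{-1/2},\qquad\|\mathsf R\|_{L^2_+\to H^2_-}\lec|\om|^{1/2},\qquad\|\mathsf TQ\|_{H^2_-\to L^2_-}\lec|\om|^{-1},
\]
the last by an integration by parts. Write $\mathsf M=\mathsf M_s+\mathsf M_w$, where $\mathsf M_s$ keeps the first two rows and $\mathsf M_w$ the third. Then $\|\mathsf M\mathsf M_s\|\lec|\om|^{-1/2}$ and $\mathsf M_w^2=0$. Hence $\|\mathsf M^3\|\lec|\om|^{-1/2}$, and $(1-\mathsf M(\om))^{-1}$ is uniformly bounded for large $|\om|$.

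\medskip
\textbf{Step 3.} $1-\mathsf M(\om)$ is injective for every real $\om$.

By complex conjugation we may assume $\om\ge0$. An element of the kernel is bounded together with its derivative, and it satisfies
\[
 (L\mp\om)z_\pm=\Pi^\perp Qw\pm i\Pi z_\pm,\qquad w=2\mathsf T(\om)Qf,\qquad f:=\tfrac12(z_++z_-).
\]
Pairing with $q$ gives $(\om+i)(z_\pm|q)=0$, so $\Pi z_\pm=0$.

Let $\om=0$. Then $L(z_+-z_-)=0$, so $z_\pm=f$. Also $w=2Qf$, so $(L-2Q^2)f$ is a multiple of $q$. The operator $L-2Q^2$ is injective and maps $xq'$ to $-2q$. Thus $f$ is a multiple of $xq'$. Since $(xq'|q)=-\frac12(q|q)\neq0$, we get $f=0$.

Let $\om>0$. As $r\to\infty$, we have $w=c_2e^{-ikr}+o(1)$. If $\om>1$, then also $z_+=c_1e^{-i\sqrt{\om-1}\,r}+o(1)$. These expansions may be differentiated. Moreover $z_-'\to0$, and $z_+'\to0$ if $\om\le1$.

Multiply the equations for $z_\pm$ by $\bar z_\pm$. Multiply $(w-2Qf)''=-k^2w$ by $\bar w-2Q\bar f$. Integrating over $r>0$ and taking imaginary parts, we obtain
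\[
 \sqrt{\max(\om-1,0)}\,|c_1|^2=2\im(Qw|f)=-|c_2|^2/k .
\]
Hence $c_2=0$, and $c_1=0$ if $\om>1$. The condition $c_2=0$ means that $\int_\R e^{iky}(Qf)'dy=0$, and it turns the formula for $w$ into the one in \eqref{ode}.

So $f$ and $g:=\frac\om2(z_+-z_-)-\Pi Qw$ form an admissible solution of \eqref{ode}--\eqref{bc} with $(\sigma,\tau)=(\om^2,\om^2/\al^2)$. Since $\al\notin\EE$, we have $f=g=0$. Then $w=0$ and $z_\pm=0$.

By the Fredholm alternative and Step 2, $(1-\mathsf M(\om))^{-1}$ is bounded uniformly in $\om\in\R$. By Plancherel, $1-\mathcal A_0$ is invertible.

\medskip
\textbf{Step 4.} Small $a$.

As in \cite{Bec}, we treat the phase as a perturbation in operator norm. We have $\mathcal S_a=e^{i\Theta}\mathcal S_0e^{-i\Theta}$ with $\dot\Theta=a$. All norms in this step are from $L^2_tL^2_+$ to $L^2_tH^1_-$.

Let $\mathcal S^\ell$ have as its multiplier the convolution of $\mathsf R$ with the Fej\'er kernel whose Fourier transform is supported in $[-\ell,\ell]$. Since $\mathsf R$ is bounded and uniformly continuous, $\|\mathcal S^\ell-\mathcal S_0\|\to0$ as $\ell\to\infty$.

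The operator $\mathcal S^\ell$ enlarges time supports by at most $\ell$. Split the source into intervals of length $\ell$. The enlarged intervals have bounded overlap, and on each of them $\Theta$ varies by at most $3\ell a_0$. Hence
\[
 \|\mathcal S_a-\mathcal S_0\|\le2\|\mathcal S^\ell-\mathcal S_0\|+C\ell a_0 .
\]
Choosing $\ell$ large and then $a_0$ small, we obtain a uniform bound for $(1-\mathcal A_a)^{-1}$.
\end{proof}

\section{Scattering to the ground states}\label{s:scat}

In this section we prove Theorems \ref{thm:stab} and \ref{thm:main}. Let $\al\notin\EE$, and let $\uu$ be a solution with $d(\uu(t))\le\de\ll1$ on $[0,T]$.

\subsection{Modulation and the global bound}
Since $(\p_\la q_\la|q_\la)\ne0$, the implicit function theorem gives $C^1$ functions $\la(t)$ and $\theta(t)$ such that
\[
 \tilde u=e^{-i\theta}(q_\la+z),\qquad(z|q_\la)=0,\qquad|\la-1|+\|z\|_{H^1}+\|W\|_2\lec\de .
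\]
Here $W=w+e$ represents $N-Q_\la^2$. By \eqref{Z} and \eqref{transp},
\begin{align}
 (i\p_t+\dot\theta-\p_x^2-Q_\la^2)z&=Q_\la w-\beta q_\la-i\dot\la\p_\la q_\la+wz/x,\label{eqz}\\
 (\p_t+\al\p_x)W&=\al\p_x\big(2Q_\la\re z+|z|^2/x\big)-\dot\la\,x\p_\la Q_\la^2,\label{eqW}
\end{align}
where $\beta:=\dot\theta-\la^2$. Pairing \eqref{eqz} with $q_\la$ and using the orthogonality, we get
\[
 \beta(q_\la|q_\la)+i\dot\la(q_\la-z|\p_\la q_\la)=(Q_\la w|q_\la)+(wz|Q_\la).
\]
The first term on the right is real. Therefore
\begin{equation}\label{mod}
 |\dot\la|+\Big|\beta-\frac{(Q_\la w|q_\la)}{(q_\la|q_\la)}\Big|\lec\|w\|_{L^2_-}\|z\|_{L^2_-}.
\end{equation}

\begin{lem}\label{lem:glob}
We have $\mathcal N:=\|z_x\|_X+\|z\|_S+\|W\|_X\lec\de$, and hence $\|\dot\la\|_{L^1\cap L^\infty}+\|\beta\|_{L^2\cap L^\infty}\lec\de$.
\end{lem}

\begin{proof}
By approximation and lower semicontinuity of the norms, we may assume that $\uu$ is smooth. Then $\mathcal N$ is continuous in $T$ and tends to $0$ with $T$.

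The equations have the form \eqref{linsys}, with $a=\dot\theta-1=O(\de)$ and
\begin{align*}
 F&=(Q_\la^2-Q^2)z+(Q_\la w-\beta q_\la-\Pi^\perp Qw)-i\dot\la\p_\la q_\la+wz/x,\\
 G&=2\al\p_x\big((Q_\la-Q)\re z\big)-\dot\la\,x\p_\la Q_\la^2+\al\p_x(|z|^2/x).
\end{align*}
By \eqref{mod} and \eqref{hardy}, all terms except the last one in each line are $O(\de\mathcal N)$ in $X'$. Likewise, $(z|q)=(z|q-q_\la)$ is $O(\de\mathcal N)$ in $L^2_t$.

The two remaining terms are dominated by $Y|z|/|x|$, where $Y:=|w|+|z_x|+|z/x|$. By Lemma \ref{lem:bil} and \eqref{hardy}, they are $O((\de+\mathcal N)^2)$ in $X'$. Proposition \ref{prop:led} now gives $\mathcal N\lec\de+\mathcal N^2$, and the claim follows by continuity in $T$.
\end{proof}

For the next two subsections we put $\zeta:=e^{-i\theta}z$ and $V:=w/x$. Then
\begin{equation}\label{eqzeta}
 (i\p_t-\p_x^2)\zeta=V\tilde u+F_1=V\zeta+F_0,
\end{equation}
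where $F_1:=e^{-i\theta}(Q_\la^2z-\beta q_\la-i\dot\la\p_\la q_\la)$ and $F_0:=F_1+e^{-i\theta}Q_\la w$. Lemma \ref{lem:glob} gives
\[
 \|F_1\|_{L^2_tH^1_+}+\|F_0\|_{L^2_tL^2_+}\lec\de .
\]
Lemma \ref{lem:lin} alone gives scattering of $\zeta$ only in $\dot H^{1/2}$. We must still exclude a loss of mass to low frequencies and a loss of energy to high frequencies.

\subsection{Convergence in $L^2$}

\begin{lem}\label{lem:L2}
If $d(\uu(t))\le\de$ for all $t\ge0$, then $e^{it\p_x^2}\zeta(t)$ converges in $L^2$ as $t\to\infty$.
\end{lem}

\begin{proof}
Let $\|h\|_{(R)}:=R^{-1/4}\|h\|_{L^4_tL^4(A_R)}$ and $c(s):=\min(s,s^{-1/8})$. For $h=e^{-it\p_x^2}P_\mu\fy$ with $\fy$ odd, we claim that
\begin{equation}\label{free}
 \|h\|_{(R)}\lec c(R\mu)\|\fy\|_2,\qquad\|h\|_{L^2_tL^2_-}\lec\min(\mu^{1/2},\mu^{-1/2})\|\fy\|_2 .
\end{equation}
The second bound follows from \eqref{hardy} and the smoothing estimate $\|h_x\|_X+\mu\|h\|_X\lec\mu^{1/2}\|\fy\|_2$.

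The first bound is scale invariant, so let $\mu=1$ and $\|\fy\|_2=1$. For $R\le1$ it follows from $\|h(\cdot,x)\|_{L^4_t}\le|x|\|h_x\|_{L^4_tL^\infty_x}\lec|x|$. For $R>1$, the Strichartz and smoothing estimates give
\[
 \|h\|_{L^4_tL^4(A_R)}\le\|h\|_{L^6_{t,x}}^{3/4}\|h\|_{L^2_tL^2(A_R)}^{1/4}\lec R^{1/8}.
\]

Now let $b_R:=\|\zeta\|_{(R)}$ on $[0,T]$. This sequence is in $\ell^2(2^{\mathbb Z})$, because $\zeta$ is odd and bounded in $H^1$. By H\"older,
\[
 R^{1/4}\|V\zeta\|_{L^{4/3}_tL^{4/3}(A_R)}\lec\|w\|_Xb_R\lec\de b_R .
\]
Decompose the Duhamel formula for \eqref{eqzeta} into frequencies $\mu$, and decompose $V\zeta$ into the regions $A_{R'}$. To each piece apply \eqref{free}, its dual, and the Christ--Kiselev lemma. The latter applies since the time exponents $4/3$ and $2$ of the sources are less than $4$. We obtain
\[
 b_R\lec\sum_\mu c(R\mu)\Big[\|P_\mu\zeta(0)\|_2+\min(\mu^{1/2},\mu^{-1/2})\|F_0\|_{L^2_tL^2_+}+\de\sum_{R'}c(R'\mu)b_{R'}\Big].
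\]
The matrix $c(R\mu)$ is bounded on $\ell^2$ by Schur's test. So $\|b\|_{\ell^2}\lec\de$, uniformly in $T$.

The dual estimates also bound $\|e^{it_2\p_x^2}\zeta(t_2)-e^{it_1\p_x^2}\zeta(t_1)\|_2$ for $t_1<t_2$ by the norms $\|F_0\|_{L^2_tL^2_+}+\|b\|_{\ell^2}$ taken over $[t_1,\infty)$. These tend to $0$ as $t_1\to\infty$.
\end{proof}

\subsection{High frequencies}

\begin{lem}\label{lem:high}
For dyadic $K\ge1$,
\[
 \|P_{>K^4}\zeta_x(T)\|_2^2\lec\|P_{>K}\zeta_x(0)\|_2+K^{-1}.
\]
\end{lem}

\begin{proof}
By approximation, we may assume that $\uu$ is smooth. Then $V=n-Q_\la^2$ is a smooth bounded real potential. Let $h$ be the odd solution of
\[
 (i\p_t-\p_x^2)h=Vh,\qquad h(T)=P_{>K^4}^2\zeta(T).
\]
We have $\|h(T)\|_{H^1}\lec1$ and $\|h(T)\|_{H^{1/2}}\lec K^{-2}$. The norm $\|h(t)\|_2$ is conserved, and Lemma \ref{lem:bil} gives $\|Vh\|_{X'}\lec\de(\|h\|_{L^\infty_tL^2}+\|h\|_S)$. So by Lemma \ref{lem:lin},
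\begin{equation}\label{hsmall}
 \|h\|_{L^\infty_tH^{1/2}}+\|h_x\|_X+\|h\|_S\lec K^{-2}.
\end{equation}

The odd part of \eqref{eqW} is $\dot V=-\al e_x/x-\dot\la\p_\la Q_\la^2$. For odd $h_1,h_2$, integration by parts and Lemma \ref{lem:glob} give
\begin{equation}\label{Vt}
 \int_0^T\Big|\int\dot Vh_1\bar h_2\,dx\Big|dt\lec\|\p_x(h_1\bar h_2/x)\|_{X'}+\|h_1\|_{L^\infty_tL^2}\|h_2\|_{L^\infty_tL^2}.
\end{equation}

We first bound $H:=\|h\|_{L^\infty_tH^1}$. We have
\[
 \frac d{dt}\int|h_x|^2-V|h|^2\,dx=-\int\dot V|h|^2dx,
\]
and $\int|V||h|^2\le\|w\|_2\|h/x\|_2\|h\|_\infty\lec\de H^2$. By Lemma \ref{lem:bil} and \eqref{hsmall}, $\|\p_x(|h|^2/x)\|_{X'}\lec(1+H)^{1/2}$. Thus $H^2\lec\de H^2+(1+H)^{1/2}$, which gives $H\lec1$.

Next consider the mixed energy
\[
 I(t):=\re\int\zeta_x\bar h_x-V\tilde u\bar h\,dx .
\]
When we differentiate it and use \eqref{eqzeta} and the equation for $h$, the terms containing $\dot\zeta$ cancel. What remains is
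\[
 \dot I=\re\int F_1\p_t\bar h-V\p_t(e^{-i\theta}q_\la)\bar h-\dot V\tilde u\bar h\,dx .
\]
In the first term, substitute $\dot h=-i(h_{xx}+Vh)$ and integrate by parts once. Its time integral is at most
\[
 C\|F_1\|_{L^2_tH^1_+}\big(1+\|w\|_{L^\infty_tL^2}\big)\|h_x\|_X\lec K^{-2}.
\]
The second term has the coefficient $\p_t(e^{-i\theta}Q_\la)=O(e^{-|x|/2})$ in front of $w\bar h$. It contributes $O(\|w\|_X\|h_x\|_X)=O(K^{-2})$.

For the third term we use \eqref{Vt} and
\[
 |\p_x(\tilde u\bar h/x)|\le|\p_x(Q_\la h)|+(|\zeta_x|+|\zeta/x|)\,|h/x|+|h_x|\,|\zeta/x| .
\]
By \eqref{hsmall} and Lemma \ref{lem:bil}, the first two summands are $O(K^{-2})$ in $X'$. The last is $O(K^{-1})$, by Lemma \ref{lem:bil} with $Y=h_x$, since $\|h_x\|_X^{1/2}\lec K^{-1}$ and $H\lec1$. Hence $|I(T)-I(0)|\lec K^{-1}$.

At each time, $\int|V\tilde uh|\lec\|h\|_\infty\lec\|h\|_2^{1/2}H^{1/2}\lec K^{-1}$. Therefore
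\[
 \|P_{>K^4}\zeta_x(T)\|_2^2=\re\int\zeta_x(0)\bar h_x(0)\,dx+O(K^{-1}).
\]
Splitting $\zeta(0)$ at frequency $K$, we bound the integral by $H\|P_{>K}\zeta_x(0)\|_2+CK\|h(0)\|_2$. With \eqref{hsmall}, this proves the lemma.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
The bounds of Lemma \ref{lem:glob} hold on $[0,\infty)$. Since $\dot\la\in L^1$, the limit $\la_+:=\lim_{t\to\infty}\la(t)$ exists.

The right side of \eqref{eqW} belongs to $X'$ on $[0,\infty)$. Its norm on $[t,\infty)$ tends to $0$ by dominated convergence. By Lemma \ref{lem:lin}, $W(t,\cdot+\al t)$ converges in $L^2$. Equivalently, $e^{-i\al tD}(N-Q_{\la(t)}^2)$ converges in $L^2(\R^3)$. In particular $\|w(t)\|_{L^2_-}\to0$, so $\dot\theta\to\la_+^2$ by \eqref{mod}.

By Lemma \ref{lem:L2}, $e^{it\p_x^2}\zeta(t)$ converges in $L^2$. By Lemma \ref{lem:high}, its high frequencies are small in $H^1$ uniformly in $t$. So it converges in $H^1$.

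Thus $U(-t)(\uu(t)-\QQ_{\la(t),\theta(t)})$ has a limit $\uu_+$ in $\HH$, of norm $O(\de)$. Replacing $\la(t)$ by $\la_+$ gives \eqref{scatQ}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The set $\EE$ is finite by Proposition \ref{prop:fin}. For every $\al$, Theorem \ref{thm:bdd} shows that (c) is equivalent to (3).

Let $\al\notin\EE$, and take $\e$ so small that $C\e\le\de_0$ in Theorem A. After a time translation, Theorem \ref{thm:stab} shows that (b) implies (2). Finally, (1) and (2) exclude each other, because $\|u(t)\|_{L^4(\R^3)}$ tends to $0$ in the first case and to $\|Q_{\la_+}\|_{L^4(\R^3)}>0$ in the second.
\end{proof}

\end{document}
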